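# Optimal regularity for stable solutions of semilinear elliptic equations with convex nonlinearity

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $u$ be a stable solution of $-\Delta u=f(u)$ in $B_1\subset\mathbb R^n$, with $f$ nonnegative, nondecreasing and convex. For $3\le n\le 9$ we prove that $u\in C^{\alpha_n}_{\rm loc}$, where $\alpha_n=2-\frac n2+\sqrt{n-1}$. In particular, $u$ is $C^1$ up to dimension 6. In every dimension we prove that $u\in W^{3,2}_{\rm loc}$. The estimates do not depend on $f$, and both are sharp in each dimension. As consequences, we solve the regularity problem for MEMS nonlinearities in the optimal range $n\le6$, and we show that the singular set always has codimension at least 6.

## 1. Introduction

We study the equation $-\Delta u=f(u)$ in an open set $\Omega\subset\mathbb R^n$. Throughout,

$$f:\mathbb R\to[0,+\infty]\ \text{ is nondecreasing, convex and lower semicontinuous.}\tag{H}$$

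We write $f'$ for the left derivative, with $f'=+\infty$ where $f=+\infty$. A *stable solution* is a distributional solution $u\in W^{1,2}_{\rm loc}(\Omega)$ with $f(u),f'(u)\in L^1_{\rm loc}(\Omega)$ and

$$Q(\varphi):=\int\big(|\nabla\varphi|^2-f'(u)\varphi^2\big)\ge0\qquad\text{for all }\varphi\in C_c^\infty(\Omega).$$

This is the class studied in [CFRS] and [FF]. It contains the extremal solutions of the Gelfand problem $-\Delta u=\lambda f(u)$, $u|_{\partial\Omega}=0$. It also covers MEMS problems, in which $f$ blows up at a finite level.

### 1.1. Known results

*Boundedness.* After the work of Crandall and Rabinowitz [CR], Brezis [B] asked whether extremal solutions are bounded for $n\le9$. This was proved for $n\le3$ by Nedev [N], and for $n=4$ by Cabré [C1] and Villegas [V2]. Cabré, Sanchón and Spruck [CSS] reached $n=5$, assuming $f'\le C_\varepsilon f^{1+\varepsilon}$ at infinity for every $\varepsilon>0$. Cabré, Figalli, Ros-Oton and Serra [CFRS] solved the problem by proving a $C^{0,\varepsilon}$ estimate for $n\le9$, with a small dimensional exponent $\varepsilon$.

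*Hölder exponents.* Quantitative proofs are given in [C2], and for sign-changing $f$ in [PZZ] and [HZZ]. The exponents in [HZZ] are $\frac12$, $\sqrt2-1$ and $\sqrt3-\frac32$ for $n=3,4,5$, and are left unspecified for $6\le n\le 9$. For $n=2$, Figalli and Franceschini [FF] proved a $C^{1,1}$ estimate under (H). For radial solutions, Villegas [V1] proved the sharp bound $|u'(r)|\le Cr^{\alpha_n-1}$, where

$$\alpha_n:=2-\frac n2+\sqrt{n-1}.$$

Without symmetry, to our knowledge, no universal Lipschitz estimate was known in any dimension $n\ge3$.

*Sobolev estimates.* Under its growth condition, [CSS] gives $f'(u)\in L^p$ for $p<3$, and $f(u)\in L^p$ for $p<n/(n-4)$ when $n\ge6$. For general $f$ and $n$, the known bounds include $\nabla u\in L^{2+\varepsilon}$, $D^2u\in L^1$ and $f'(u)f(u)\in L^1$; see [CFRS, HZZ, N, FF]. Cabré and Capella [CC] proved that radial solutions belong to $W^{3,2}$.

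### 1.2. New results

For $1<\alpha<2$ we write $C^\alpha=C^{1,\alpha-1}$.

**Theorem 1.** *Let $3\le n\le9$ and let $u$ be a stable solution in $B_1$. Then*

$$\|u\|_{C^{\alpha_n}(\overline B_{1/2})}\le C(n)\|u\|_{L^1(B_1)}.$$

*The exponent $\alpha_n$ cannot be increased.*

| $n$ | 3 | 4 | 5 | 6 | 7 | 8 | 9 |
|---|---|---|---|---|---|---|---|
| $\alpha_n\approx$ | 1.914 | 1.732 | 1.5 | 1.236 | 0.949 | 0.646 | 0.328 |

Thus stable solutions satisfy a universal gradient estimate if and only if $n\le6$.

**Theorem 2.** *Let $n\ge2$ and let $u$ be a stable solution in $B_1$. Then*

$$\|u\|_{W^{3,2}(B_{1/2})}^2+\int_{B_{1/2}}f'(u)f(u)^2\le C(n)\|u\|^2_{L^1(B_1)}.$$

*In no dimension $n\ge 2$ can $W^{3,2}$ be replaced by $W^{3,p}$ with $p>2$, or by $W^{k,2}$ with real $k>3$.*

In particular, $f(u)\in L^{2n/(n-2)}_{\rm loc}$ for $n\ge3$, with no growth condition on $f$.

**Corollary 3 (global estimate).** *Let $3\le n\le9$, let $\Omega$ be a bounded $C^3$ domain, and let $f$ be real-valued. Every stable solution $u\in C^2(\Omega)\cap C(\overline\Omega)$ with $u=0$ on $\partial\Omega$ satisfies $\|u\|_{C^{\alpha_n}(\overline\Omega)}\le C(\Omega)\|u\|_{L^1(\Omega)}$.*

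Put $F(t)=\int_0^tf$. We say that $f$ is of *MEMS type* if $f<\infty$ on $(-\infty,1)$ and $F(1)=\infty$.

**Corollary 4 (MEMS).** *Let $n\le6$ and let $u\ge0$ be a stable solution in $B_1$. Then*

$$\sup_{B_{1/2}}F(u)\le C\|u\|_{L^1(B_1)}^2 .$$

*Hence $u<1$ if $f$ is of MEMS type. If in addition $f(0)>0$, the extremal solution in any bounded $C^3$ domain satisfies $\sup u^*<1$.*

This fails for $n\ge7$, as $u=1-|x|$ and $f(t)=(n-1)/(1-t)$ show. Regularity for $n\le 6$ was posed as an open problem in [C2]; see also [PV]. Bruera and Cabré [BC] proved it under an additional Crandall–Rabinowitz condition on $ff''/(f')^2$. Peng and Villegas [PV] proved it for radial solutions.

**Corollary 5 (singular set).** *Let $n\ge7$ and let $u$ be the lower semicontinuous representative of a stable solution. Then $\dim_{\mathcal H}\{u=+\infty\}\le n-6$. If $f$ is of MEMS type, then $\dim_{\mathcal H}\{u=1\}\le n-4$.*

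For real-valued $f$, the set $\{u=+\infty\}$ is the whole singular set [FF]. The previous bound valid for all such $f$ was $n-2$, also from [FF]. That paper obtains $n-6$, $n-4$ and finer $f$-dependent bounds under further asymptotic hypotheses on $f$. We do not claim that Corollary 5 is sharp.

We treat only the Laplacian, whereas [CSS] allows measurable coefficients. Some structure beyond $f\ge0$ is necessary: under that assumption alone there is no $W^{2,p}$ estimate for any $p>1$ [HZZ].

### 1.3. The idea

The test function of [CFRS] is $x\cdot\nabla u$ times a power of $|x|$. With the power needed to reach $\alpha_n$, the angular derivatives enter with the wrong sign. We use instead the positive part of

$$\xi=-(b\,x\cdot\nabla u+\Delta_Su),$$

where $\Delta_S$ is the spherical Laplacian. Convexity of $f$ makes $\xi$ a subsolution of the linearized equation. The sign of $f$ then lets us remove the positive part from the resulting inequality. For $b=\alpha_n+n-2$, what remains is a square plus an exact derivative, and the constant is the same as for radial solutions.

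Testing stability with $f(u)$, as we do in Section 5, goes back to [N] and [CSS]. Step 3 of that section is a second-order version of the inequality of Sternberg and Zumbrun [SZ]. Functions of the Hessian were used as test functions for a free boundary problem by Jerison and Savin [JS].

## 2. Preliminaries

Constants $C,c>0$ depend only on $n$ and on the exponents under discussion. The class of stable solutions, with $f$ allowed to vary, is invariant under $u\mapsto a\,u(x_0+r\,\cdot)+a'$ for $a,r>0$ and $a'\in\mathbb R$. It is also invariant under adding dummy variables.

The following approximation is essentially in [CFRS, Section 4].

**Lemma 2.1.** *Let $u$ be a stable solution in $\Omega$ and let $B\Subset\Omega$ be a ball. Then $u$ is the $L^1(B)$ limit of stable solutions $u_k\in C^\infty(B)$ whose nonlinearities $f_k\in C^\infty(\mathbb R)$ satisfy (H).*

*Proof.* Let $\varrho\in C_c^\infty(0,1)$ be a probability density, and set

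$$g_k(t)=f(-\infty)+\int_{-\infty}^t\min\{f',k\},\qquad f_k(t)=\int_0^1 g_k(t-\tau/k)\varrho(\tau)\,d\tau.$$

The $f_k$ are smooth and Lipschitz, they satisfy (H), and $f_k'\le f'$ and $f_k\uparrow f$.

Let $u_0\le u$ be the harmonic function in $u+W_0^{1,2}(B)$. Monotone iteration from $u_0$ gives solutions $u_k\in u+W^{1,2}_0(B)$ of $-\Delta u_k=f_k(u_k)$ with $u_0\le u_k\le u_{k+1}\le u$. They are smooth in $B$. They are stable because $f_k'(u_k)\le f'(u)$.

Let $\tilde u=\lim u_k$ and $w=u-\tilde u\ge0$. Then $f_k(u_k)\uparrow f(\tilde u)$, and

$$\int_B|\nabla(u-u_k)|^2=\int_B(f(u)-f_k(u_k))(u-u_k)\le\int_Bf(u)(u-u_0)<\infty.$$

So $w\in W^{1,2}_0(B)$. By dominated convergence and convexity,

$$\int|\nabla w|^2\le\int(f(u)-f(\tilde u))w\le\int f'(u)w^2.$$

Hence $w$, extended by zero, minimizes $Q$ in a slightly larger ball, and there $-\Delta w=f'(u)w\ge0$. Since $w$ vanishes on an open set, $w\equiv0$. ∎

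By a *smooth solution* we mean a stable solution in a neighborhood of $\overline B_1$ with $u$ and $f$ of class $C^\infty$. By Lemma 2.1, scaling and covering, it suffices to prove the $C^{\alpha_n}$ and $W^{3,2}$ estimates for smooth solutions, with any fixed smaller ball in place of $B_{1/2}$. Until the end of Section 5, $u$ is a smooth solution.

We use the interpolation inequality

$$\|u\|_{W^{k-1,2}(B_1)}\le\varepsilon\|D^ku\|_{L^2(B_1)}+C_\varepsilon\|u\|_{L^1(B_1)}\tag{2.1}$$

and the absorption argument of Simon [S].

**Lemma 2.2.** *Fix $k\ge1$ and $\theta\in(0,1)$. Suppose that, for every $\varepsilon>0$, all smooth solutions satisfy*

$$\|D^ku\|_{L^2(B_\theta)}\le\varepsilon\|D^ku\|_{L^2(B_1)}+C_\varepsilon\|u\|_{L^1(B_1)}.$$

*Then they satisfy $\|u\|_{W^{k,2}(B_{1/2})}\le C\|u\|_{L^1(B_1)}$.*

*Proof.* Let $S<\infty$ be the supremum of $r^{k+n/2}\|D^ku\|_{L^2(B_r(x))}$ over all balls with $B_{2r}(x)\subset B_1$. Cover such a ball $B_r(x)$ by $C$ balls $B_{\theta r/2}(y)$ with $y\in B_r(x)$, and apply the rescaled hypothesis in each $B_{r/2}(y)$. This gives $S\le C\varepsilon S+CC_\varepsilon\|u\|_{L^1(B_1)}$. Take $\varepsilon$ small, and interpolate to bound the lower derivatives. ∎

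Set

$$v=-u,\qquad h=\Delta v=f(u)\ge0,\qquad L=\Delta+f'(u).$$

The operator $\Delta_S=\sum_{i<j}(x_i\partial_j-x_j\partial_i)^2$ commutes with $\Delta$. Differentiating the equation gives

$$Lv_{ij}=f''(u)u_iu_j,\qquad Lh=f''(u)|\nabla u|^2\ge0,\tag{2.2}$$

$$L(x\cdot\nabla v)=2h,\qquad L(\Delta_Sv)=f''(u)\sum_{i<j}(x_iu_j-x_ju_i)^2\ge0.\tag{2.3}$$

For smooth $\xi$ and Lipschitz $\eta$ with compact support in $B_1$, integration by parts gives

$$Q(\xi\eta)=\int\xi^2|\nabla\eta|^2-\int\eta^2\xi L\xi,\qquad Q(\xi_+\eta)=\int\xi_+^2|\nabla\eta|^2-\int\eta^2\xi_+L\xi.\tag{2.4}$$

If $L\xi\ge g\ge0$, then $\xi_+L\xi\ge\xi_+g\ge\xi g$. Stability therefore yields our basic tool:

$$L\xi\ge g\ge0\quad\Longrightarrow\quad\int\xi g\,\eta^2\le\int\xi_+^2|\nabla\eta|^2.\tag{2.5}$$

**Proposition 2.3.** *In every dimension, $\|u\|_{W^{2,2}(B_{1/2})}\le C\|u\|_{L^1(B_1)}$.*

*Proof.* For $\tau>0$, the function $\xi=x\cdot\nabla v+\tau h$ satisfies $L\xi\ge2h$. Take a cutoff $\eta$ equal to 1 on $B_{1/2}$. By (2.5),

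$$2\tau\int h^2\eta^2\le2\int|\nabla u|\,h\,\eta^2+C\int_{B_1}\big(|\nabla u|^2+\tau^2h^2\big).$$

Young's inequality gives

$$\int_{B_{1/2}}h^2\le C\tau\int_{B_1}h^2+C_\tau\int_{B_1}|\nabla u|^2.$$

Also $\|D^2u\|_{L^2(B_{1/4})}\le C(\|h\|_{L^2(B_{1/2})}+\|u\|_{L^1(B_1)})$. Choose $\tau$ small and then use (2.1). Lemma 2.2 applies with $k=2$. ∎

Define

$$N(r)=\Big(r^{-n}\int_{B_r}|\nabla u|^2\Big)^{1/2}.$$

Proposition 2.3, scaling and Poincaré's inequality give

$$N(1/2)\le C\|u\|_{L^1(B_1)},\qquad r^{2-n}\int_{B_{r/2}}|D^2u|^2\le CN(r)^2\quad(0<r\le1).\tag{2.6}$$

## 3. The weighted inequality, and dimensions 7, 8, 9

Let $3\le n\le9$ and $0<\beta\le\alpha_n$. Note that $\alpha_n<2$. Put

$$b=\beta+n-2,\qquad\gamma=\beta+\frac{n-2}2,\qquad\kappa=2b-\gamma^2=n-1-(\gamma-1)^2.$$

Then $\kappa>0$ for $\beta<\alpha_n$. For $\beta=\alpha_n$ we have $\kappa=0$ and $\gamma-1=\sqrt{n-1}$.

Write $x=e^t\omega$ with $\omega\in S^{n-1}$. Let $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ be the norm and scalar product of $L^2(S^{n-1})$. For real $a$ put $\mu_a=a(a+n-2)$. Thus $\mu_\beta=\beta b$, and $\mu_0,\mu_1,\mu_2,\dots$ are the eigenvalues of $-\Delta_S$. In this section and the next, an integer subscript $k$ on $V$, $Z$ or $X$ denotes the projection on the $k$-th eigenspace. Define

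$$V=e^{-\beta t}v,\qquad Z=\partial_tV,\qquad X=bZ+(\Delta_S+\mu_\beta)V,$$

$$\mathcal R=\langle(\Delta_S+\mu_\beta)V,\Delta_SV\rangle=\sum_{k\ge1}\mu_k(\mu_k-\mu_\beta)\|V_k\|^2.$$

**Proposition 3.1.** *For every Lipschitz function $\zeta(t)$ with compact support in $(-\infty,0)$,*

$$\int\Big[\big(\kappa\zeta^2+2(\gamma-1)\zeta\zeta'-\zeta'^2\big)\|X\|^2+2b\zeta^2\|\nabla_SZ\|^2+(\gamma\zeta-\zeta')^2\|X_-\|^2+2\zeta\zeta'\mathcal R\Big]dt\le0.\tag{3.1}$$

*Proof.* Let $\xi=b\,x\cdot\nabla v+\Delta_Sv$. By (2.3), $L\xi\ge2bh\ge0$. In polar coordinates,

$$\xi=e^{\beta t}X,\qquad h=e^{(\beta-2)t}(X+\partial_tZ+\beta Z).$$

Take $\eta=e^{-\gamma t}\zeta$ in (2.5). Since $dx=e^{nt}dt\,d\omega$, the exponentials cancel, and

$$2b\int\zeta^2\langle X,X+\partial_tZ+\beta Z\rangle\,dt\le\int(\gamma\zeta-\zeta')^2\big(\|X\|^2-\|X_-\|^2\big)dt.\tag{3.2}$$

Differentiating the definition of $X$ gives $b(\partial_tZ+\beta Z)=\partial_tX-\Delta_SZ$. Therefore

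$$\begin{aligned}2b\langle X,\partial_tZ+\beta Z\rangle&=\frac d{dt}\|X\|^2-2\langle bZ+(\Delta_S+\mu_\beta)V,\Delta_SZ\rangle\\&=\frac d{dt}\big(\|X\|^2-\mathcal R\big)+2b\|\nabla_SZ\|^2.\end{aligned}$$

Insert this in (3.2) and integrate by parts in $t$. ∎

Wherever $\zeta'=\delta\zeta$ for a constant $\delta$, the integrand in (3.1) equals $\zeta^2\mathcal B_\delta$, where

$$\mathcal B_\delta=\big(\kappa+2(\gamma-1)\delta-\delta^2\big)\|X\|^2+2b\|\nabla_SZ\|^2+(\gamma-\delta)^2\|X_-\|^2+2\delta\mathcal R.$$

Note that $\mathcal B_0\ge0$. In general the integrand is at least $-C(\zeta^2+\zeta'^2)(\|X\|^2+|\mathcal R|)$. Moreover,

$$|X|+|\nabla_SV|+|\Delta_SV|\le C|x|^{1-\beta}\big(|\nabla u|+|x||D^2u|\big).$$

Since $\mathcal R=\|\Delta_SV\|^2-\mu_\beta\|\nabla_SV\|^2$, it follows from (2.6) that

$$\int_{\log(r/4)}^{\log(r/2)}\big(\|X\|^2+|\mathcal R|\big)dt\le Cr^{2-2\beta}N(r)^2\qquad(0<r\le1).\tag{3.3}$$

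**Lemma 3.2.** *The inequality*

$$\mathcal B_\delta\ge c\,e^{(2-2\beta)t}\int_{S^{n-1}}|\nabla u(e^t\omega)|^2d\omega\tag{3.4}$$

*holds in the following cases.*

*(a) $7\le n\le9$, $\beta=\alpha_n$ and $\delta=1$.*

*(b) $3\le n\le6$, $1<\beta\le\alpha_n$, and a suitable $\delta=\delta(n,\beta)\in(0,1]$. One can take $\delta$ bounded away from zero for $\beta$ in compact subsets of $(1,\alpha_n)$.*

*Proof.* Let $Y=\|X\|^2+\|\nabla_SZ\|^2$. We have

$$(\mu_\beta-\mu_k)V_k=X_k-bZ_k,\qquad\sum_{k\ge1}\|Z_k\|^2\le\|\nabla_SZ\|^2.\tag{3.5}$$

Since $\beta$ is not an integer, this gives

$$|\mathcal R|+\|\Delta_SV\|^2+\|\nabla_SV\|^2\le C_\beta Y,$$

with $C_\beta$ locally bounded in $\beta\in(0,2)\setminus\{1\}$. Also $b\,e^{-\beta t}\partial_tv=X-\Delta_SV$. So $Y$ controls both the angular and the radial part of the gradient in (3.4), and it suffices to prove $\mathcal B_\delta\ge cY$.

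*Case (a).* Here $\beta<1$, so $\mathcal R\ge0$. The coefficient of $\|X\|^2$ in $\mathcal B_1$ is $2\sqrt{n-1}-1>0$.

*Case (b) with $\beta<\alpha_n$.* Here $\kappa>0$ and $\gamma>1$. Thus $\mathcal B_\delta\ge(\min\{\kappa,2b\}-\delta^2-2C_\beta\delta)Y$, and any small $\delta$ works, locally uniformly in $\beta$.

*Case (b) with $\beta=\alpha_n$.* Now $\kappa=0$, and we need the term $\|X_-\|^2$. Put $s=\sqrt{n-1}$ and

$$d=\mu_\beta-\mu_1=2s+n-\frac{n^2}4.$$

We have $2d>s$. Indeed, this is the inequality $6\sqrt{n-1}>n(n-4)$, which holds for $3\le n\le6$.

Since $1<\beta<2$, only the term $k=1$ of $\mathcal R$ can be negative. By (3.5),

$$\mathcal R\ge-\frac{s^2}d\|X_1-bZ_1\|^2.$$

The odd part of a nonnegative function $g$ on the sphere has squared norm

$$\tfrac12\|g\|^2-\tfrac12\int g(\omega)g(-\omega)\,d\omega\le\tfrac12\|g\|^2.$$

First spherical harmonics are odd. Taking $g=X_+$, we get

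$$\|X_1-bZ_1\|\le2^{-1/2}\|X\|+\|X_-\|+b\|\nabla_SZ\|.$$

Since $s^2/(2d)<s$, Young's inequality gives

$$\mathcal R\ge-(s-c)\|X\|^2-C\|X_-\|^2-C\|\nabla_SZ\|^2.$$

As $\gamma-1=s$, we conclude that

$$\mathcal B_\delta\ge(2c\delta-\delta^2)\|X\|^2+(2b-2C\delta)\|\nabla_SZ\|^2+\big((\gamma-\delta)^2-2C\delta\big)\|X_-\|^2.$$

Take $\delta$ small. ∎

**Proposition 3.3.** *For $\beta$ and $\delta$ as in Lemma 3.2, and $0<\rho\le r\le1$,*

$$N(r)\le C\Big(r^{\beta-1}N(1)+(\rho/r)^{1+\delta-\beta}N(\rho)\Big).\tag{3.6}$$

*Proof.* We may assume $r\le1/4$. Let $\chi_\rho(t)$ be the piecewise linear cutoff that equals 1 on $[\log\frac\rho2,\log\frac14]$ and vanishes outside $[\log\frac\rho4,\log\frac12]$. Use

$$\zeta=\chi_\rho\min\{1,(e^t/r)^\delta\}$$

in (3.1). On $[\log r,\log\frac14]$ the integrand is $\mathcal B_0\ge0$. On $[\log\frac\rho2,\log r]$ use (3.4). On the two cutoff intervals use (3.3). We obtain

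$$\int_{B_r\setminus B_\rho}\Big(\frac{|x|}r\Big)^{2\delta}|x|^{2-2\beta-n}|\nabla u|^2\le CN(1)^2+C\Big(\frac\rho r\Big)^{2\delta}\rho^{2-2\beta}N(\rho)^2.$$

In both cases of Lemma 3.2 we have $2+2\delta-2\beta\le n$. So the weight on the left is at least $r^{2-2\beta-n}$. For the same reason,

$$r^{-n}\int_{B_\rho}|\nabla u|^2\le(\rho/r)^{2+2\delta-2\beta}N(\rho)^2.$$

These bounds give (3.6). ∎

**Proof of the estimate in Theorem 1 for $7\le n\le9$.** Take $\beta=\alpha_n$ and $\delta=1$, and let $\rho\to0$ in (3.6). Since $u$ is smooth, $N(\rho)$ stays bounded. Hence $N(r)\le Cr^{\alpha_n-1}N(1)$. Apply this in the balls $B_{1/4}(x)$, $x\in B_{1/4}$, and use (2.6):

$$\int_{B_r(x)}|\nabla u|^2\le Cr^{n-2+2\alpha_n}\|u\|_{L^1(B_1)}^2\qquad(r\le1/4).$$

Morrey's Dirichlet growth theorem gives the estimate. ∎

## 4. Dimensions 3 to 6

Now $1<\alpha_n<2$, and we must account for the linear part of $u$. Write $p=\nabla u(0)$.

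We use a standard fact. Let $0<\sigma<1$, and suppose that $\int_{B_r(x)}h\le Kr^{n-1+\sigma}$ for all $x\in B_{1/2}$ and $r\le1/16$. Then

$$\|\nabla u\|_{C^{0,\sigma}(B_{1/4})}\le C(K+N(1)).\tag{4.1}$$

To see this, let $w$ be the Newtonian potential of $\tilde h=h\mathbf 1_{B_{1/2}}$. Summing over dyadic annuli gives $|\nabla w|\le CK$ in $B_{1/2}$. For $x,y\in B_{1/2}$ with $|x-y|=r$, it also gives

$$|\nabla w(x)-\nabla w(y)|\le C\int_{B_{2r}(x)}\frac{\tilde h(z)\,dz}{|z-x|^{n-1}}+C\int_{B_{3r}(y)}\frac{\tilde h(z)\,dz}{|z-y|^{n-1}}+Cr\int_{|z-x|>2r}\frac{\tilde h(z)\,dz}{|z-x|^{n}}\le CKr^\sigma.$$

The function $u-w$ is harmonic in $B_{1/2}$, so (4.1) follows.

**Step 1: a $C^{1,\sigma_0}$ estimate.** Take $\beta=1$ in Proposition 3.1. Then $\kappa>0$. The term $k=1$ of $\mathcal R$ vanishes, so (3.5) still gives $|\mathcal R|\le C(\|X\|^2+\|\nabla_SZ\|^2)$. Hence there is a small dimensional $\sigma_0\in(0,\alpha_n-1)$ with

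$$\mathcal B_{-\sigma_0}\ge c\|X\|^2.$$

For $\beta=1$, neither $X$ nor $\mathcal R$ changes when an affine function is added to $v$. By Taylor's formula, $\|X\|^2+|\mathcal R|=O(e^{2t})$ as $t\to-\infty$.

Use $\zeta=e^{-\sigma_0t}\chi_\rho$ in (3.1) and let $\rho\to0$. The error from the inner cutoff is $O(\rho^{2-2\sigma_0})$ and disappears. With (3.3) for the outer cutoff, we get

$$\int_{-\infty}^{\log(1/4)}e^{-2\sigma_0t}\|X\|^2dt\le CN(1)^2.$$

By the divergence theorem, $\int_{S^{n-1}}X\,d\omega=(n-1)r^{1-n}\int_{B_r}h$ at $t=\log r$. Since $\int_{B_r}h$ is nondecreasing in $r$, integration over $[\log r,\log2r]$ gives

$$\int_{B_r}h\le Cr^{n-1+\sigma_0}N(1)\qquad(r\le1/8).$$

Apply this in the balls $B_{1/2}(x)$, $x\in B_{1/2}$, and use (4.1). We find $|p|\le CN(1)$ and, after scaling,

$$\sup_{B_\rho}|\nabla u-p|\le C(\rho/r)^{\sigma_0}N(r)\qquad(0<4\rho\le r\le1).\tag{4.2}$$

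**Step 2: raising the exponent.** Consider the statement that all smooth solutions satisfy

$$N(r)\le C_\sigma\big(r^\sigma N(1)+|\nabla u(0)|\big)\qquad(0<r\le1).\tag{$*_\sigma$}$$

By (4.2), it holds for $\sigma=\sigma_0$.

Suppose that $(*_\sigma)$ holds, and let $\beta\in(1,\alpha_n]$ satisfy $\beta-1<\sigma+\delta(n,\beta)$. By scaling, $N(\theta r)\le C_\sigma(\theta^\sigma N(r)+|p|)$ for $0<\theta\le1$. Then (3.6) with $\rho=\theta r$ gives

$$N(r)\le Cr^{\beta-1}N(1)+CC_\sigma\theta^{1+\delta-\beta+\sigma}N(r)+CC_\sigma\theta^{1+\delta-\beta}|p|.$$

The exponent $1+\delta-\beta+\sigma$ is positive. A small fixed $\theta$ therefore lets us absorb the middle term, and $(*_{\beta-1})$ follows.

Since $\delta$ is bounded below on compact subsets of $(1,\alpha_n)$, finitely many such steps prove $(*_\sigma)$ for any given $\sigma<\alpha_n-1$. Choose such a $\sigma$ with $\sigma>\alpha_n-1-\delta(n,\alpha_n)$. One more step proves $(*_{\alpha_n-1})$.

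**Step 3: conclusion.** Let $\sigma=\alpha_n-1$ and normalize $N(1)=1$. We claim that

$$\int_{B_r}h\le Cr^{n-1+\sigma}\qquad(0<r\le1/2).\tag{4.3}$$

Let $r_*=\min\{|p|^{1/\sigma},1/2\}$. Since $|p|\le C$, we have $r_*^\sigma\le|p|\le Cr_*^\sigma$. For $r\ge r_*$, (2.6) and $(*_\sigma)$ give

$$\int_{B_r}h\le Cr^{n-1}N(2r)\le Cr^{n-1+\sigma}.$$

This proves the claim if $p=0$.

Suppose $p\ne0$. By $(*_\sigma)$, $N(r_*)\le C|p|$. By (4.2), there is a dimensional $\theta\le1/16$ such that $|\nabla u-p|\le|p|/8$ in $B_{4\rho}$, where $\rho=\theta r_*$. Let $B'=B_\rho(3\rho p/|p|)\subset B_{4\rho}$. Then

$$\sup_{B_\rho}u\le u(0)+\tfrac98\rho|p|<u(0)+\tfrac32\rho|p|\le\inf_{B'}u.$$

Since $f$ is nondecreasing,

$$\sup_{B_\rho}h\le\inf_{B'}h\le C\rho^{-n}\int_{B_{r_*}}h\le Cr_*^{\sigma-1}.$$

As $\sigma<1$, this gives (4.3) for $r\le\rho$. For $\rho\le r\le r_*$, use the bound at $r_*$. The claim is proved.

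Apply (4.3), rescaled, in the balls $B_{1/2}(x)$, $x\in B_{1/2}$. By (4.1),

$$\|\nabla u\|_{C^{0,\alpha_n-1}(B_{1/4})}\le CN(1).$$

Using this for $u(\cdot/2)$ together with (2.6), we obtain the estimate in Theorem 1 for $3\le n\le6$. ∎

## 5. The $W^{3,2}$ estimate

Let $n\ge2$. Put

$$A=\|u\|_{W^{2,2}(B_1)},\qquad\Lambda=\|u\|_{W^{3,2}(B_1)}\ge A,$$

$$H=|D^2u|,\qquad m=Lh=f''(u)|\nabla u|^2,\qquad P=\big(H^2+f'(u)|\nabla u|^2\big)^{1/2}.$$

Fix nonnegative cutoffs $\chi\in C_c^\infty(B_1)$ and $\eta\in C_c^\infty(B_{1/4})$, with $\chi=1$ on $B_{1/2}$ and $\eta=1$ on $B_{1/8}$.

Let $\mathcal M$ be the centered Hardy–Littlewood maximal function of $\chi H$, and set $\Psi=\mathcal M+|\nabla u|$. The maximal operator is bounded on $L^2(\mathbb R^n)$ and, by Kinnunen's theorem [K], on $W^{1,2}(\mathbb R^n)$. Hence

$$\|\Psi\|_{L^2(B_1)}\le CA,\qquad\|\Psi\|_{W^{1,2}(B_1)}\le C\Lambda.$$

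**Step 1: $P\le C\Psi$ in $B_{1/4}$.** Clearly $H\le\mathcal M$ there. Fix $x\in B_{1/4}$ with $q=\nabla u(x)\ne0$, and put $a=f'(u(x))^{1/2}$. We must show that $a|q|\le C\Psi(x)$.

Let $r\le1/4$. By Taylor's formula with integral remainder, the mean of $|u(y)-u(x)-q\cdot(y-x)|$ over $B_r(x)$ is at most $r^2\mathcal M(x)$. On a fixed fraction of this ball, $q\cdot(y-x)\ge r|q|/2$.

Suppose that $r\mathcal M(x)\le c_0|q|$, with $c_0$ small. Chebyshev's inequality shows that $u\ge u(x)$, and hence $f'(u)\ge a^2$, on a fixed fraction of $B_r(x)$. On the other hand, stability tested with a cutoff gives $\int_{B_r(x)}f'(u)\le Cr^{n-2}$. So, for a dimensional $C_0$,

$$r\mathcal M(x)\le c_0|q|\quad\Longrightarrow\quad ra<C_0.$$

If $a\le4C_0$, then $a|q|\le4C_0\Psi(x)$. Otherwise take $r=C_0/a$. The implication forces $r\mathcal M(x)>c_0|q|$, that is, $a|q|<(C_0/c_0)\mathcal M(x)$.

**Step 2: the term containing $f''$.** By (2.4) and $hm\ge0$, we have $Q(h\chi)\le CA^2$. The form $Q$ is nonnegative, so its bilinear form satisfies the Cauchy–Schwarz inequality. Also $Q(\psi)\le\|\nabla\psi\|_{L^2}^2$, because $f'\ge0$. Thus, for $\psi\in W_0^{1,2}(B_{1/2})$,

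$$\int m\psi=-Q(h\chi,\psi)\le CA\|\nabla\psi\|_{L^2}.$$

Take $\psi=\Psi\eta^2$ and use Step 1:

$$\int mP\eta^2\le CA\Lambda.\tag{5.1}$$

**Step 3: the direction of the Hessian.** Let $G=|D^3u|^2-|\nabla H|^2\ge0$. By stability, (2.4), (2.2) and (5.1),

$$\int G\eta^2=\sum_{i,j}Q(v_{ij}\eta)-Q(H\eta)\le\int H^2|\nabla\eta|^2+\int mH\eta^2\le CA\Lambda.\tag{5.2}$$

Where $H>0$, write $D^2v=HE$ with $|E|=1$. Then $G=H^2|\nabla E|^2$. Define the vector field $W$ by

$$W_k=\sum_{i,j}\big(v_{ij}\,\partial_iv_{jk}-v_{jk}\,\partial_iv_{ij}\big).$$

The derivatives of $H$ cancel in this expression, leaving

$$W_k=H^2\sum_{i,j}(E_{ij}\partial_iE_{jk}-E_{jk}\partial_iE_{ij}).$$

Also $W=0$ where $H=0$. Hence $|W|\le CH\sqrt G$ almost everywhere.

**Step 4: the gradient of $h$.** Since $f'(u)u_j=h_j=\sum_i\partial_iv_{ij}$, differentiating $P^2$ gives

$$\tfrac12\nabla P^2=W+\tfrac12m\nabla u.$$

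Let $P_\varepsilon=(P^2+\varepsilon^2)^{1/2}$. Since $\nabla h\cdot\nabla u=f'(u)|\nabla u|^2\le P^2$, we obtain

$$\nabla h\cdot\nabla P_\varepsilon\le C|\nabla h|\sqrt G+\tfrac12mP.$$

Set $I=\int|\nabla h|^2\eta^2$. Multiply the identity $f'(u)h=m-\Delta h$ by $P_\varepsilon\eta^2$, integrate by parts, and let $\varepsilon\to0$. By Step 1, (5.1) and (5.2),

$$\begin{aligned}\int f'(u)hP\eta^2&\le\frac32\int mP\eta^2+CI^{1/2}\Big(\int G\eta^2+\int P^2|\nabla\eta|^2\Big)^{1/2}\\&\le CA\Lambda+C(A\Lambda I)^{1/2}.\end{aligned}$$

Now multiply the same identity by $h\eta^2$. Since $mh\ge0$ and $0\le h\le\sqrt n\,P$,

$$I\le\int f'(u)h^2\eta^2+CAI^{1/2}\le CA\Lambda+C(A\Lambda I)^{1/2}.$$

Hence $I\le CA\Lambda$.

**Step 5: conclusion.** Interior estimates for $\Delta v=h$ give

$$\|D^3u\|^2_{L^2(B_{1/16})}\le C(I+A^2)\le CA\Lambda.$$

By (2.1) and Young's inequality, the right side is at most $\varepsilon\|D^3u\|_{L^2(B_1)}^2+C_\varepsilon\|u\|_{L^1(B_1)}^2$ for any $\varepsilon>0$. Lemma 2.2 with $k=3$ proves the $W^{3,2}$ estimate.

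By Lemma 2.1 and covering, this estimate holds for every stable solution, in $B_{3/4}$ as well as in $B_{1/2}$. In particular $f(u)=-\Delta u\in W^{1,2}(B_{3/4})$. Testing stability with $f(u)$ times a cutoff bounds $\int_{B_{1/2}}f'(u)f(u)^2$. This proves the estimate in Theorem 2. ∎

## 6. Sharpness

**Theorem 1.** Let $\alpha=\alpha_n$ and consider the classical example $u=-|x|^\alpha$. It solves the equation with

$$f(t)=\alpha(\alpha+n-2)|t|^{1-2/\alpha}\quad(t<0),\qquad f(t)=+\infty\quad(t\ge0).$$

This $f$ satisfies (H), and

$$f'(u)=\frac{(2-\alpha)(\alpha+n-2)}{|x|^2}=\frac{(n-2)^2}{4|x|^2}.$$

So $u$ is stable by Hardy's inequality, and it lies in no better Hölder space. By Lemma 2.1, no better estimate holds for smooth solutions either.

**Theorem 2.** Let $n=2$. Fix a smooth, convex, nondecreasing function $g$ with $g=0$ on $(-\infty,-1]$ and $g(0)=1$. For $0<\varepsilon\le1$, let $U$ be the radial solution of

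$$-\Delta U=1+\varepsilon g(U),\qquad U(0)=0.$$

It is radially decreasing, so $1\le-\Delta U\le2$ and $-|x|^2/2\le U\le-|x|^2/4$.

For small $\rho$, the function $u=\rho^2U(\cdot/\rho)$ solves the equation with $f(t)=1+\varepsilon g(t/\rho^2)$. It satisfies $|u|\le1$ in $B_1$, and $f'(u)\le C\varepsilon\rho^{-2}\mathbf 1_{B_{2\rho}}$. The planar Hardy inequality

$$\int_{B_1}|\nabla\varphi|^2\ge\frac14\int_{B_1}\frac{\varphi^2}{|x|^2\log^2(e/|x|)}$$

shows that $u$ is stable in $B_1$ when $\varepsilon=c|\log\rho|^{-2}$.

However, $\Delta u$ changes by $\varepsilon$ between the origin and $\partial B_{2\rho}$. So every Hölder seminorm of $\Delta u$ tends to infinity as $\rho\to0$. By the Sobolev embedding in the plane, $u$ is unbounded in $W^{3,p}(B_{1/2})$ for $p>2$, and in $W^{k,2}(B_{1/2})$ for $k>3$. Adding dummy variables gives examples for all $n\ge2$. ∎

## 7. Proofs of the corollaries

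For the statements up to the boundary we use [CFRS, Theorem 1.5]. It says the following. Let $n\le9$, let $\Omega$ be a bounded $C^3$ domain, and let $f$ be real-valued and satisfy (H). Then stable solutions $u\in C^2(\Omega)\cap C(\overline\Omega)$ with zero boundary values satisfy

$$\|u\|_{C^{0,\varepsilon}(\overline\Omega)}\le C(\Omega)\|u\|_{L^1(\Omega)}\tag{7.1}$$

for some $\varepsilon=\varepsilon(n)>0$.

**Proof of Corollary 3.** Here constants may depend on $\Omega$. We have $u\ge0$, and we normalize $\|u\|_{L^1(\Omega)}=2|\Omega|$, so that $\max u\ge2$. By (7.1), there is $\rho=\rho(\Omega)>0$ such that $u\ge1$ on some ball $B_{2\rho}(x_0)\subset\Omega$, and $u\le1$ within distance $2\rho$ of $\partial\Omega$.

Testing the equation with a cutoff in $B_{2\rho}(x_0)$ gives $f(1)\le C$. Hence $0\le-\Delta u\le C$ within distance $2\rho$ of $\partial\Omega$. Boundary $W^{2,p}$ estimates bound $u$ in $C^{1,\sigma}$, for every $\sigma<1$, within distance $\rho$ of $\partial\Omega$. Theorem 1 covers the rest of $\Omega$. ∎

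**Proof of Corollary 4.** Adding dummy variables, we may assume $3\le n\le6$. Let $K=\|u\|_{L^1(B_1)}$. Theorem 1 and covering give $\|u\|_{C^{\alpha_n}(B_{3/4})}\le CK$.

Fix $x_0\in B_{1/2}$ and put $\ell(r)=\min_{\overline B_r(x_0)}u$ for $0\le r\le1/8$. This function is nonincreasing and $CK$-Lipschitz. By the monotonicity of $f$ and the divergence theorem,

$$f(\ell(r))\le\frac1{|B_r|}\int_{B_r(x_0)}f(u)\le\frac1{|B_r|}\int_{\partial B_r(x_0)}|\nabla u-\nabla u(x_0)|\le CKr^{\alpha_n-2}.$$

Since $\alpha_n>1$,

$$F(u(x_0))-F(\ell(1/8))=\int_0^{1/8}f(\ell(r))\,|\ell'(r)|\,dr\le CK^2.$$

Also $F(\ell(1/8))\le\ell(1/8)f(\ell(1/8))\le CK^2$. This proves the estimate.

The extremal solution $u^*$ is the increasing limit, as $\lambda\uparrow\lambda^*$, of the minimal solutions $u_\lambda$ of $-\Delta u=\lambda f(u)$ with zero boundary values. These are classical and stable, and $0\le u_\lambda<1$. After replacing $f$ by an affine function above $\max u_\lambda$, we may apply (7.1). It gives $u_\lambda\le1/2$ in a fixed neighborhood of $\partial\Omega$. Outside that neighborhood, the estimate just proved gives $\lambda F(u_\lambda)\le C(\Omega)$. Since $F(1)=\infty$, it follows that $\sup u^*<1$. ∎

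**Proof of Corollary 5.** Write $(g)_r$ for the mean of $g$ on $B_r(x)$, and let $h=f(u)$. Fix $0<\beta<2$. By Theorem 2, $|\nabla h|^2\in L^1_{\rm loc}$. The density theorem for integrable functions [EG, §2.4.3] gives

$$\int_{B_r(x)}|\nabla h|^2=o(r^{n-6+2\beta})\qquad\text{as }r\to0$$

for all $x$ outside a set of zero $\mathcal H^{n-6+2\beta}$ measure.

Fix such a point $x$, and let constants depend on $u$ and $x$. Poincaré's inequality gives $|(h)_{r/2}-(h)_r|\le Cr^{\beta-2}$, and therefore $(h)_r\le Cr^{\beta-2}$ for small $r$. The spherical mean of $u$ about $x$ has derivative $-\frac rn(h)_r$ and tends to $u(x)$ as $r\to0$. Hence

$$u(x)<\infty,\qquad (u)_r\ge u(x)-Cr^\beta.$$

Letting $\beta\downarrow0$ proves the first assertion.

Now let $f$ be of MEMS type, and suppose that $u(x)=1$ at such a point. Jensen's inequality gives

$$f(1-Cr^\beta)\le f((u)_r)\le(h)_r\le Cr^{\beta-2}.$$

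Thus $f(t)\le C(1-t)^{1-2/\beta}$ near $t=1$. For $\beta>1$ this contradicts $F(1)=\infty$. Letting $\beta\downarrow1$ proves the second assertion. ∎
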